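\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{proposition}[lemma]{PROPOSITION}
\newtheorem{corollary}[lemma]{COROLLARY}
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{remarks}[lemma]{REMARKS}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\Od}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\sh}{\mathsf s}
\newcommand{\ch}{\mathsf c}
\DeclareMathOperator{\kap}{cap}
\DeclareMathOperator{\Kap}{Cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}

\title{Cubic capacity, Wiener's test and removable sets\\
for the critical planar Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

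\begin{document}
\maketitle

\begin{abstract}
Let $m_h(x)$ be the magnetization at $x$ of the critical Ising model on $\Z^2$
in an arbitrary external field $h\colon\Z^2\to[0,\infty]$. The choice
$h=\infty\cdot 1_A$ fixes the spins on a set $A$ to be $+1$. We determine
$m_h(x)$ up to universal factors, in terms of a capacity defined by a triple
integral with kernel $\diam^{-1/4}$. A Wiener test for this capacity decides
whether the field screens long range correlations.

As an application, plus conditions on a compact set in the plane disappear in
the scaling limit exactly when its Bessel capacity $C_{5/4,3/2}$ is zero.

This carries the capacity criterion of R.\,Pemantle and Y.\,Peres for plus
boundary conditions from trees to the square lattice. It also extends the
estimate of F.\,Camia, C.\,Garban and C.\,Newman for constant fields to all
nonnegative fields.
\end{abstract}

\section{Preliminaries and main results}

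Let $\mu$ be the Gibbs measure of the nearest neighbor Ising ferromagnet on
$\Z^2$ at the critical temperature, and let $\la\cdot\ra$ denote its
expectation. This measure is unique, and it is the limit of the measures on
boxes with free boundary conditions. We write $|\cdot|$ for the maximum norm
and, for integers $r\ge1$,
\[
 B(x,r):=\{y\in\Z^2\colon |y-x|\le r\},\qquad
 \partial B(x,r):=\{y\in\Z^2\colon |y-x|=r\}.
\]
The letters $c$ and $K$ stand for universal constants in $(0,\infty)$ which may
change from line to line, and $f\approx g$ means $cg\le f\le Kg$.

A \emph{field} is a function $h\colon\Z^2\to[0,\infty]$. It is \emph{finite} if
it is real and has finite support. For finite $h$ let
\[
 X_h:=\sum\nolimits_a h(a)\sigma_a,\qquad w_h:=e^{X_h}/\la e^{X_h}\ra,\qquad
 \mu_h:=w_h\,\mu .
\]
If $h$ has finite support but takes the value $\infty$, let
$\mu_h:=\lim_{t\to\infty}\mu_{h\wedge t}$. In both cases we put
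\[
 m_h(x):=\mu_h(\sigma_x),\qquad
 \tau_h(x,y):=\Cov_{\mu_h}(\sigma_x,\sigma_y),\qquad \tau:=\tau_0 .
\]
For a general field, $m_h$ is the supremum of $m_g$ over all finite $g\le h$.
A set $A$ is identified with the field $\infty\cdot1_A$. So, for finite $A$,
the measure $\mu_A$ is $\mu$ conditioned on all spins in $A$ being $+1$.

Besides the inequalities of Griffiths and FKG we need four general facts. They
hold for ferromagnetic pair interactions on finite graphs, and the inequalities
pass to the infinite volume limit.
\begin{itemize}
\item[(I1)] For $h\ge0$, we have
$-2\,m_h(z)\,\tau_h(x,y)\le \partial\tau_h(x,z)/\partial h(y)\le0$.
\item[(I2)] In zero field, the joint cumulant $U_4$ of four spins satisfies
\[
 U_4(x,a_1,a_2,a_3)\ge-2\,\tau(x,a_1)\,\tau(a_2,a_3).
\]
\item[(I3)] The partition function does not vanish if the field is complex and
has strictly positive real part at every vertex (Lee and Yang \cite{LY}).
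\item[(I4)] Let $g$ take values in $[-\infty,\infty]$ and $h$ in $[0,\infty]$,
with $|g|\wedge h<\infty$. Then $m_{g+h}-m_{g-h}\le 2m_h$
(Ding, Song and Sun \cite[Theorem 1.1]{DSS}).
\end{itemize}
The upper bound in (I1) is the GHS inequality \cite{GHS}. The lower bounds in
(I1) and (I2) follow by expanding Ginibre's inequality \cite{Gin}: for
independent copies $\sigma,\sigma'$, the products
\[
 (\sigma_x-\sigma'_x)(\sigma_y-\sigma'_y)(\sigma_z+\sigma'_z),\qquad
 (\sigma_x-\sigma'_x)(\sigma_{a_1}-\sigma'_{a_1})
 (\sigma_{a_2}+\sigma'_{a_2})(\sigma_{a_3}+\sigma'_{a_3})
\]
have nonnegative expectation. By (I1), $\tau_h$ decreases with $h$. Hence, for
all fields $g,h,h'$,
\begin{equation}\label{sub}
 m_{g+h+h'}-m_{g+h}\le m_{g+h'}-m_g,\qquad\mbox{in particular}\quad
 m_{h+h'}\le m_h+m_{h'} .
\end{equation}

Let $\phi$ be the critical FK--Ising measure on the edges of $\Z^2$, and let
$\phi^1_{x,R}$ be the one on $B(x,R)$ with wired boundary. Giving independent
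fair signs to the clusters of a configuration $\omega$ with law $\phi$ produces
$\mu$ (see \cite{Gri}). The following estimates are known.
\begin{itemize}
\item[(F1)] Under any boundary conditions, the probability of an open circuit
in $B(x,2r)\setminus B(x,r)$ around $B(x,r)$ is at least $c$. So is the
probability that no open path joins $\partial B(x,r)$ to $\partial B(x,2r)$.
\item[(F2)] We have $\tau(x,y)\approx(1+|x-y|)^{-1/4}$ and, for $r\le R$,
\[
 \phi^1_{x,R}(x\lr\partial B(x,R))\approx R^{-1/8},\quad
 \phi^1_{x,R}(B(x,r)\lr\partial B(x,R))\approx(r/R)^{1/8}.
\]
\item[(F3)] Let $R\ge2r$. If the event $H$ depends on the edges in $B(x,r)$
and $H'$ on the edges in $\Z^2\setminus B(x,R)$, then
$|\phi(H\cap H')-\phi(H)\phi(H')|\le Kr/R$. Moreover, with $\phi$-probability
at least $1-Kr/R$, the restriction of $\omega$ to $\{r\le|\cdot-x|\le R\}$ has
at most one cluster meeting both boundaries.
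\end{itemize}
For (F1) and (F2) see \cite{DHN,CDH}. As for (F3), the influence of the
boundary conditions on $\partial B(x,R)$ on an edge at $x$ has order $1/R$, by
\cite{HS}. The first claim is then \cite[Theorem 1.6, (ii) and (v)]{DM}. The
second follows from part (iv) of that theorem and the quasi-multiplicativity of
four-arm probabilities \cite{CDH}.

For a finitely supported measure $\nu$ on $\Z^2$ with total mass $\|\nu\|$ we
define the \emph{cubic energy}
\[
 \En(\nu):=\sum\nolimits_{a_1,a_2,a_3}
 \frac{\nu(a_1)\,\nu(a_2)\,\nu(a_3)}{(1+\diam\{a_1,a_2,a_3\})^{1/4}} .
\]
The \emph{capacity} of a field $h$ with finite support is
\begin{equation}\label{cap}
 \kap h:=\max\bigl\{\|\nu\|\colon 0\le\nu\le h,\ \En(\nu)\le\|\nu\|\bigr\}.
\end{equation}
It increases with $h$. For a finite set $A\ne\emptyset$, scaling shows that
$(\kap A)^{-2}$ is the least energy of a probability measure on $A$.

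\begin{lemma}\label{elem}
Let $h$ be a field with finite support.
\begin{itemize}
\item[\rm(a)] $\kap h\le(1+\diam\supp h)^{1/8}$, and $\kap h=\kap(h\wedge t)$
for large $t$.
\item[\rm(b)] If $\supp h$ is covered by $p$ sets, then one of them, say $V$,
satisfies $\kap(h1_V)\ge p^{-3/2}\kap h$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu$ attain the maximum in (\ref{cap}). Part (a) follows from
$\|\nu\|\ge\En(\nu)\ge\|\nu\|^3(1+\diam\supp h)^{-1/4}$. For (b), choose $V$
with $\nu(V)\ge\|\nu\|/p$. Then $\En(1_V\nu)\le p\,\nu(V)$, so
$p^{-1/2}1_V\nu$ is admissible for $h1_V$.
\end{proof}

Let $T_0(x):=\{x\}$ and $T_n(x):=\{y\colon 2^{n-1}\le|y-x|<2^n\}$, $n\ge1$, be
the dyadic shells around $x$. For a field $h$ let
\[
 k_n(h,x):=2^{-n/8}\kap(h1_{T_n(x)}),\qquad n\ge0 .
\]
By Lemma \ref{elem}(a), $k_n(h,x)\le2$. We shall prove two theorems about these
numbers.

\begin{theorem}[Capacity estimate]\label{main}
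For every field $h$ and every $x\in\Z^2$,
\begin{equation}\label{series}
 m_h(x)\approx\sum\nolimits_{n\ge0}2^{-n/8}\,k_n(h,x).
\end{equation}
In particular, if $h$ is supported by $B(x,r)$ and $|z-x|\ge2r$, then
\begin{equation}\label{far}
 m_h(z)\approx|z-x|^{-1/4}\kap h .
\end{equation}
\end{theorem}

The role of an escape probability is played by
\[
 e_h(x):=\lim_{N\to\infty}\ \limsup_{z\to\infty}\
 \frac{\tau_{h1_{B(x,N)}}(x,z)}{\tau(x,z)}\in[0,1],
\]
the fraction of the long range correlation which survives in the field $h$.
The limit in $N$ is decreasing, by (I1).

\begin{theorem}[Wiener's test]\label{wiener}
Let $h$ be a field, $x\in\Z^2$, and
\begin{equation}\label{W}
 W:=\sum\nolimits_{n\ge0}k_n(h,x)^2 .
\end{equation}
Then $e_h(x)\ge1-KW$, and $e_h(x)=0$ if $W=\infty$. Consequently,
\[
 \lim_{r\to\infty}e_{h1_{B(x,r)^c}}(x)=
 \begin{cases}0,&\mbox{if }W=\infty,\\ 1,&\mbox{if }W<\infty.\end{cases}
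\]
\end{theorem}

In the first case we say that $h$ \emph{screens} $x$.

For a compact set $E\subset\mathbb R^2$ let
$E_n:=\{x\in\Z^2\colon\dist(x,nE)\le1\}$. We call $E$ \emph{removable} if, for
every compact $D$ disjoint from $E$, the total variation distance between the
laws of $\sigma|_{D_n}$ under $\mu_{E_n}$ and under $\mu$ tends to $0$ as
$n\to\infty$.

\begin{corollary}\label{removable}
For every compact $E\subset\mathbb R^2$ the following are equivalent.
\begin{itemize}
\item[\rm(1)] $E$ is removable.
\item[\rm(2)] $\iiint(\diam\{a_1,a_2,a_3\})^{-1/4}\,d\nu^{\otimes3}=\infty$
for every probability measure $\nu$ on $E$.
\item[\rm(3)] The Bessel capacity $C_{5/4,3/2}(E)$ is zero.
\end{itemize}
\end{corollary}

\begin{corollary}\label{regular}
Let $0<\alpha\le2$, and let $A\subset\Z^2$ be such that $\#(A\cap B(a,r))$ is
comparable to $r^\alpha$, uniformly in $a\in A$ and $r\ge1$. Let $x\in A$ and
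$0<t\le1$. Then, with constants depending on $A$,
\[
 m_{t1_A}(x)\approx
 \begin{cases}
 t^{1/(8\alpha-1)},&\mbox{if }\alpha>1/4,\\
 t\log(2/t),&\mbox{if }\alpha=1/4,\\
 t,&\mbox{if }\alpha<1/4.
 \end{cases}
\]
Each of the fields $t1_A$ and $\infty\cdot1_A$ screens $x$ if and only if
$\alpha\ge1/8$.
\end{corollary}

\begin{remarks}{\rm
1. On trees, Pemantle and Peres \cite{PP} showed that the influence of plus
boundary conditions is governed by an $L^3$ capacity (see \cite{AB} for sparse
fields on trees). Their proof rests on an exact recursion, which a lattice does
not have. Theorem \ref{main} solves the corresponding problem for $\Z^2$. Their
criteria for free and spin-glass boundary conditions are not treated here.

2. For $A=\Z^2$, Corollary \ref{regular} is the estimate $t^{1/15}$ of
\cite{CGN}. For a line it gives $t^{1/7}$. Exact asymptotics for plus
conditions on the boundary of a simply connected domain are in \cite{CHI}. We
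know of no earlier two-sided estimate for arbitrary sets or fields in $\Z^2$.

3. The probability that a critical cluster \emph{hits} a set is comparable to a
Riesz capacity in high-dimensional percolation \cite{ASS,Sch} and for the free
field on the metric graph in dimensions $d\ge3$, $d\ne6$ \cite{CGLZ}; see
\cite{Hit} for loop soups and SLE. In our problem the set changes the measure,
and the answer is of a different kind. If $\alpha=1/8$ in Corollary
\ref{regular}, then $\kap(A\cap B(x,r))$ has order $r^{1/8}(\log r)^{-1/2}$, by
(\ref{capreg}). The Hausdorff content and the Riesz capacity of index $1/8$
have the orders $r^{1/8}$ and $r^{1/8}(\log r)^{-1}$.
}\end{remarks}

\section{Odd and even parts of a field}

Let $\E_{x,R}$ be the conditional expectation under $\mu$ given the spins at
distance at least $R$ from $x$. If $f$ depends on the spins in $B(x,R)$, then
$\E_{x,R}f$ depends on those in $\partial B(x,R)$. Its value when they are all
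$+1$ is denoted by $[f]_{x,R}$. The words \emph{odd} and \emph{even} refer to
the flip $\sigma\mapsto-\sigma$.

The next lemma is derived from (F1) and (F3) in the Appendix. All that matters
about the exponent $1/3$ is that it exceeds $2\cdot1/8$.

\begin{lemma}\label{mix}
Let $f$ depend on the spins in $B(x,r)$, and let $R\ge2r$.
\begin{itemize}
\item[\rm(a)] $|\E_{x,R}f|\le K\la|f|\ra$.
\item[\rm(b)] If $f$ is even, then
$|\E_{x,R}f-\la f\ra|\le K(r/R)^{1/3}\la|f|\ra$.
\end{itemize}
\end{lemma}

Let $\Od(x,r)$ be the set of odd increasing functions of the spins in $B(x,r)$.
If $f\in\Od(x,r)$ and $R\ge r$, then $\E_{x,R}f\in\Od(x,R)$, and its supremum
norm is $[f]_{x,R}$.

\begin{lemma}\label{glue}
Let $f\in\Od(x,r)$ and $f'\in\Od(y,r')$.
\begin{itemize}
\item[\rm(a)] If $R\ge2r$, then $[f]_{x,R}\approx(r/R)^{1/8}[f]_{x,2r}$.
\item[\rm(b)] If $|x-y|\ge4(r+r')$, then
\[
 \la ff'\ra\approx(rr')^{1/8}|x-y|^{-1/4}\,[f]_{x,2r}\,[f']_{y,2r'} .
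\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We represent the plus measure on $B(x,R)$ by $\phi^1_{x,R}$. Given
$\omega$, the odd function $\E_{x,2r}f$ has mean zero unless
$B(x,2r)\lr\partial B(x,R)$. So (F2) gives the upper bound.

The conditional mean of $f$ given $\omega$ is nonnegative, since $f$ is odd and
increasing. Let $H$ be the event that $B(x,2r)\setminus B(x,r)$ contains an
open circuit around $B(x,r)$ and that the outermost one, $\gamma$, is connected
to $\partial B(x,R)$. The circuit $\gamma$ and the event $H$ are determined by
the edges on and outside $\gamma$. Given these edges, on $H$, the spins inside
$\gamma$ have plus boundary conditions. So $f$ has conditional mean at least
$[f]_{x,2r}$. Finally, $H$ occurs if there is such a circuit and
$B(x,r)\lr\partial B(x,R)$. Thus $\phi^1_{x,R}(H)\ge c(r/R)^{1/8}$, by FKG,
(F1) and (F2).

(b) Let $R:=\lfloor|x-y|/2\rfloor$. By the Markov property,
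\[
 \la ff'\ra=\la\E_{x,R}f\cdot\E_{y,R}f'\ra\le[f]_{x,R}\,[f']_{y,R},
\]
and (a) gives the upper bound.

Given $\omega$, both $f$ and $f'$ are increasing functions of independent signs
and have mean zero. By Harris' inequality, $ff'$ has nonnegative conditional
mean. Let $H$ be the event that both annuli contain open circuits as above and
that the two outermost circuits are connected. Conditioning as in (a), we get
$\la ff'\ra\ge\phi(H)[f]_{x,2r}[f']_{y,2r'}$. By FKG and (F1),
$\phi(H)\ge c\,\phi(B(x,r)\lr B(y,r'))$. Conditioning on the edges outside the
two balls and using (F2), we see that
\[
 \tau(x,y)\le K(rr')^{-1/8}\phi(B(x,r)\lr B(y,r')).
\]
This gives the lower bound.
\end{proof}

For a finite field $h$ we split $w_h=\sh_h+\ch_h$, where
\[
 \sh_h:=\sinh X_h/\la\cosh X_h\ra,\qquad
 \ch_h:=\cosh X_h/\la\cosh X_h\ra .
\]
Then $\sh_h$ is odd and increasing, $\ch_h$ is even with mean $1$, and
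$m_h(z)=\la\sh_h\sigma_z\ra$. The point of the next result is (c): seen from
far away, the even part is smaller than the square of the odd part.

\begin{proposition}\label{local}
Let $h$ be a finite field supported by $B(x,r)$, let $R\ge4r$, and let
\[
 S:=\E_{x,R}\sh_h,\qquad C:=\E_{x,R}\ch_h,\qquad \kappa:=[\sh_h]_{x,R}.
\]
\begin{itemize}
\item[\rm(a)] $|S|\le\kappa\le K(r/R)^{1/8}$.
\item[\rm(b)] $m_h(z)\approx R^{1/8}|z-x|^{-1/4}\kappa$ whenever $|z-x|\ge8r$.
\item[\rm(c)] $|C-1|\le K(r/R)^{1/12}\kappa^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\theta:=[\sh_h]_{x,2r}$. Since $\la|\sh_h|\ra\le1$, Lemma \ref{mix}(a)
gives $\theta\le K$. By Lemma \ref{glue}(a), $\kappa\approx(r/R)^{1/8}\theta$.
This proves (a). Part (b) is Lemma \ref{glue}(b) with $f'=\sigma_z$ and $r'=1$.

To prove (c), let $\la\cdot\ra^\xi$ denote conditioning on the values $\xi$ on
$\partial B(x,2r)$. We apply (I4) to $th$ and to the field $g$ which equals
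$\infty\cdot\xi$ on $\partial B(x,2r)$ and vanishes elsewhere. Multiplying by
$h(a)$ and summing over $a$, we obtain
\[
 \frac d{dt}\log\bigl(\la e^{tX_h}\ra^\xi\,\la e^{-tX_h}\ra^\xi\bigr)
 \le2\,\frac d{dt}\log\la e^{tX_h}\ra,\qquad t\ge0 .
\]
Hence $u:=\E_{x,2r}w_h$ satisfies $u(\xi)u(-\xi)\le1$. For its even and odd
parts $C_0,S_0$ this means that $C_0^2-S_0^2\le1$. So $C_0-1\le\theta^2/2$.
Since $C_0-1$ has mean zero, $\la|C_0-1|\ra\le\theta^2$. Now Lemma
\ref{mix}(b), applied to $C_0-1$, yields
\[
 |C-1|\le K(r/R)^{1/3}\theta^2\le K(r/R)^{1/3-1/4}\kappa^2 .\qedhere
\]
\end{proof}

Taking $h=t1_{B(x,r)}$ in (a) and (b), letting $t\to\infty$, and using FKG, we
obtain
\begin{equation}\label{ball}
 \bigl|\la\sigma_z\mid\sigma|_{B(x,r)}\ra\bigr|\le Kr^{1/8}|z-x|^{-1/4}
 \qquad\mbox{if }|z-x|\ge8r .
\end{equation}

\section{Interaction of two separated fields}\label{two}

Throughout this section, $h$ and $h'$ are finite fields supported by $B(x,r)$
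and $B(y,r)$, respectively, and
\[
 \ell:=|x-y|\ge64r,\qquad|z-x|\ge16\ell .
\]
We put
\[
 R:=\lfloor\ell/8\rfloor,\quad \ve:=(r/\ell)^{1/12},\quad
 \lambda:=R^{1/8}|z-x|^{-1/4},\quad
 \zeta:=\la\sigma_z\mid\sigma|_{B(x,2\ell)}\ra .
\]
Let $S,C,\kappa$ be as in Proposition \ref{local}, and let $S',C',\kappa'$ be
the same objects for $h'$ and the center $y$. By Proposition \ref{local} and
(\ref{ball}),
\begin{equation}\label{list}
\begin{gathered}
 |S|\le\kappa\le K\ve,\qquad |C-1|\le K\ve\kappa^2,\qquad
 m_h(z)=\la\zeta S\ra\approx\lambda\kappa,\\
 |S'|\le\kappa'\le K\ve,\qquad |C'-1|\le K\ve\kappa'^2,\qquad
 m_{h'}(z)=\la\zeta S'\ra\approx\lambda\kappa',\\
 |\zeta|\le K\lambda .
\end{gathered}
\end{equation}
In the expectations below we first condition on the spins at distance at least
$R$ from both $x$ and $y$. This makes the two balls independent. After that,
$\sigma_z$ may be replaced by $\zeta$.

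We begin with a strict form of the subadditivity (\ref{sub}).

\begin{proposition}\label{strict}
There is an integer $L\ge64$ such that, if $\ell\ge Lr$,
\[
 m_{h+h'}(z)\le(1-c\,\kappa\kappa')\bigl(m_h(z)+m_{h'}(z)\bigr).
\]
\end{proposition}

\begin{proof}
By symmetry under the flip,
\[
 m_{h+h'}(z)=\frac{\la\zeta SC'\ra+\la\zeta S'C\ra}
 {\la\ch_h\ch_{h'}\ra+\la\sh_h\sh_{h'}\ra}.
\]
Both $\ch_h$ and $\ch_{h'}$ are combinations of products of spins with
nonnegative coefficients. So $\la\ch_h\ch_{h'}\ra\ge1$, by Griffiths'
inequality. By Lemma \ref{glue}, $\la\sh_h\sh_{h'}\ra\ge c_1\kappa\kappa'$ for a
universal $c_1>0$. By (\ref{list}), the numerator is at most
\[
 m_h(z)+m_{h'}(z)+K\ve\lambda\,\kappa\kappa'(\kappa+\kappa')
 \le(1+K_1\ve\,\kappa\kappa')\bigl(m_h(z)+m_{h'}(z)\bigr)
\]
for a universal $K_1$. We choose $L$ with $K_1L^{-1/12}\le c_1/2$. Since
$\kappa\kappa'\le K$, the claim follows.
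\end{proof}

The monotonicity of $\tau_h$ has a strict form as well.

\begin{proposition}\label{loss}
There are universal constants $c_0,K_0>0$ such that
\[
 \tau_{h+h'}(x,z)\le\tau_h(x,z)
 -\kappa'^2\bigl(c_0\,\tau_h(x,z)-K_0\,\ve\,\tau(x,z)\bigr).
\]
\end{proposition}

\begin{proof}
We add a spin $\sigma_*$ and consider the probability measure $\pi$ with
density proportional to $\exp(X_h+\sigma_*X_{h'})$ with respect to the product
of $\mu$ and a fair sign. It is ferromagnetic with a nonnegative field, and
conditioning on $\sigma_*=1$ gives $\mu_{h+h'}$. This conditioning multiplies
$\pi$ by $1+(\sigma_*-b)/(1+b)$, where $b:=\pi(\sigma_*)\in[0,1]$. Hence
\[
 \tau_{h+h'}(x,z)=\Cov_\pi(\sigma_x,\sigma_z)+\frac{U_3}{1+b}
 -\frac{\Cov_\pi(\sigma_x,\sigma_*)\Cov_\pi(\sigma_z,\sigma_*)}{(1+b)^2},
\]
where $U_3$ is the joint cumulant of $\sigma_x,\sigma_z,\sigma_*$ under $\pi$.
By GHS, $U_3\le0$, and by FKG the covariances are nonnegative. So
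\begin{equation}\label{ghost}
 \tau_{h+h'}(x,z)\le\Cov_\pi(\sigma_x,\sigma_z)
 -\tfrac14\Cov_\pi(\sigma_x,\sigma_*)\Cov_\pi(\sigma_z,\sigma_*).
\end{equation}

Let $u:=C+S$. Then $u=1+O(\ve)$. Let $\psi$ be the conditional mean of
$\sigma_x-m_h(x)$ under $\mu_h$ given the spins on $\partial B(x,R)$. It is
increasing, and
\[
 \la u\psi\ra=0,\qquad \la u\psi\zeta\ra=\tau_h(x,z).
\]
By (I4) and (F2), the oscillation of $\psi$ is at most
$2[\sigma_x]_{x,R}\le KR^{-1/8}$. Hence $|\psi|\le KR^{-1/8}$. Note also that
$R^{-1/8}\lambda\approx\tau(x,z)$.

The normalizing factor $Z:=\la uC'\ra=\la\ch_h\ch_{h'}\ra$ satisfies
$1\le Z\le1+K\ve\kappa'^2$. Using (\ref{list}), we find
\begin{align*}
 \Cov_\pi(\sigma_x,\sigma_z)
 &=\frac{\la u\psi\zeta C'\ra}Z-\frac{\la u\psi C'\ra\la u\zeta C'\ra}{Z^2}
 =\tau_h(x,z)+O(\ve\kappa'^2R^{-1/8}\lambda),\\
 \Cov_\pi(\sigma_x,\sigma_*)
 &=\frac{\la u\psi S'\ra}Z-\frac{\la u\psi C'\ra\la uS'\ra}{Z^2}
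 =\la\psi S'\ra+O(\ve\kappa'R^{-1/8}),\\
 \Cov_\pi(\sigma_z,\sigma_*)
 &=\frac{\la u\zeta S'\ra}Z-\frac{\la u\zeta C'\ra\la uS'\ra}{Z^2}
 =\la\zeta S'\ra+O(\ve\kappa'\lambda).
\end{align*}
Thus (\ref{ghost}) becomes
\begin{equation}\label{ghost2}
 \tau_{h+h'}(x,z)\le\tau_h(x,z)-\tfrac14\la\psi S'\ra\la\zeta S'\ra
 +K\ve\kappa'^2\tau(x,z).
\end{equation}

The odd part $f$ of $\psi$ belongs to $\Od(x,R)$, and $\ell\ge8R$. By Lemma
\ref{glue},
\[
 \la\psi S'\ra=\la fS'\ra\approx\kappa'[f]_{x,2R},\qquad
 \la\psi\zeta\ra=\la f\sigma_z\ra\approx\lambda[f]_{x,2R}.
\]
Since $\la\zeta S'\ra\approx\lambda\kappa'$, we conclude that
\[
 \la\psi S'\ra\la\zeta S'\ra\ge c\,\kappa'^2\la\psi\zeta\ra
 \ge c\,\kappa'^2\bigl(\tau_h(x,z)-K\ve\tau(x,z)\bigr).
\]
Inserting this in (\ref{ghost2}) finishes the proof.
\end{proof}

\section{Proof of the capacity estimate}

The lower bound comes from the Lee--Yang theorem. Its use for comparisons with
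Taylor polynomials goes back to Newman \cite{New}.

\begin{lemma}\label{taylor}
For every finite field $\nu$, every $x\in\Z^2$, and $t\ge0$,
\[
 m_{t\nu}(x)\ge t\sum_a\nu(a)\tau(x,a)
 +\frac{t^3}6\sum_{a_1,a_2,a_3}\nu(a_1)\nu(a_2)\nu(a_3)\,U_4(x,a_1,a_2,a_3).
\]
\end{lemma}

\begin{proof}
By approximation we may work in a finite box, with $\nu>0$ everywhere. The
function $F(t):=\la\sigma_xe^{tX_\nu}\ra/\la e^{tX_\nu}\ra$ is meromorphic,
nonconstant, odd, and real on the real axis. Let $\operatorname{Re}t>0$ and
$\operatorname{Re}s>0$. Applying (I3) to $t\nu$ and $t\nu+s1_{\{x\}}$, we see
that $F(t)$ is finite and different from $-\coth s$. So $F$ omits the open left
half-plane, except possibly for the point $-1$. Being open, $F$ therefore maps
the right half-plane into itself. By the Herglotz representation,
\[
 F(t)=b_0t+\sum\nolimits_{j\ge1}\frac{b_j\,t}{t^2+y_j^2}
 \qquad\mbox{with }b_j\ge0,\ y_j>0 .
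\]
For $t\ge0$ we have $t/(t^2+y^2)\ge t/y^2-t^3/y^4$. Hence
$F(t)\ge F'(0)t+F'''(0)t^3/6$, which is the claim.
\end{proof}

For the upper bound we turn Proposition \ref{strict} into a measure of small
energy by descending a tree of squares. This scheme has a model in the concave
recursions of \cite{PP} and, for a quadratic energy, in \cite{CGLZ}. Since
Proposition \ref{strict} only applies to separated squares, we use a tree of
large degree.

\begin{proposition}\label{tree}
There is an integer $M\ge2$ with the following property. Let $Q_0$ be a square
of $M^j\times M^j$ lattice points, $j\ge0$, let $h$ be a finite field supported
by $Q_0$, and let $d:=\dist(z,Q_0)\ge16M^j$. Then
\[
 m_h(z)\le Kd^{-1/4}\kap h .
\]
\end{proposition}

\begin{proof}
Let $L$ be as in Proposition \ref{strict}, $N:=4L^2$, and $M:=(2(2N)^3)^4$. We
may assume that $h\ne0$. We divide $Q_0$ repeatedly into $M^2$ congruent
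squares until single points, the leaves, are reached. We keep only the squares
on which $h$ does not vanish identically. Let $|Q|$ denote the number of points
on a side of $Q$, and let
\[
 \Phi(Q):=d^{1/4}m_{h1_Q}(z)>0,\qquad
 P(Q):=\sum\nolimits_{Q'\text{ child of }Q}\Phi(Q').
\]
By (\ref{sub}), $\Phi(Q)\le P(Q)$ unless $Q$ is a leaf. We define a measure
$\nu$ by
\[
 \nu(Q_0):=\Phi(Q_0),\qquad
 \nu(Q'):=\nu(Q)\,\Phi(Q')/P(Q)\quad\mbox{for children $Q'$ of $Q$}.
\]
Let $\rho(Q):=\nu(Q)/\Phi(Q)$. All children of $Q$ have the same value
\[
 \rho'(Q):=\rho(Q)\Phi(Q)/P(Q)\le\rho(Q)\le1 .
\]
Putting $I(Q):=|Q|^{-1/4}\nu(Q)^3$, we claim that
\begin{equation}\label{claim}
 \sum\nolimits_QI(Q)\le K\|\nu\| .
\end{equation}

A child $Q'$ of $Q$ is called \emph{heavy} if $\Phi(Q')\ge P(Q)/(2M^2)$. The
heavy children contribute at least half of $P(Q)$. A square $Q$ which is not a
leaf is called \emph{spread} if it has two heavy children whose lower left
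corners are at distance at least $L|Q|/M$. Otherwise it is called
\emph{concentrated}. We estimate the three types of squares separately.

\emph{Leaves.} For a leaf $\{a\}$,
\begin{equation}\label{leaf}
 \nu(a)\le\Phi(\{a\})=d^{1/4}\tau(a,z)\tanh h(a)\le K(1\wedge h(a)).
\end{equation}
So the leaves contribute at most $K\|\nu\|$ to (\ref{claim}).

\emph{Spread squares.} Let $Q',Q''$ be two heavy children of $Q$ as in the
definition. We apply Proposition \ref{strict} to $h1_{Q'}$ and $h1_{Q''}$, with
their corners as centers and $r=|Q|/M$. Here $\ell\le|Q|$, so (\ref{list})
gives $\kappa\ge c|Q|^{-1/8}\Phi(Q')$ and $\kappa'\ge c|Q|^{-1/8}\Phi(Q'')$.
Using (\ref{sub}) for the other children, we get
\[
 \Phi(Q)\le P(Q)\bigl(1-\delta\,|Q|^{-1/4}P(Q)^2\bigr)
\]
with a universal $\delta>0$. Since $\rho(Q)P(Q)^2\ge\nu(Q)^2$, it follows that
\[
 \delta I(Q)\le\nu(Q)\bigl(\rho(Q)-\rho'(Q)\bigr)
 =\nu(Q)\rho(Q)-\sum\nolimits_{Q'\text{ child of }Q}\nu(Q')\rho(Q').
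\]
The right side is nonnegative for every $Q$ which is not a leaf, and its sum
over all these $Q$ telescopes to at most $\|\nu\|$. So the spread squares
contribute at most $\|\nu\|/\delta$.

\emph{Concentrated squares.} Such a square $Q$ has at most $N$ heavy children.
Hence it has a child $Q^*$ with $\nu(Q^*)\ge\nu(Q)/(2N)$, and
\[
 I(Q)\le(2N)^3M^{-1/4}I(Q^*)=I(Q^*)/2 .
\]
The map $Q\mapsto Q^*$ is injective. So these squares contribute at most half
of the whole (finite) sum. This proves (\ref{claim}).

Finally, let $\hat Q$ be the union of $Q$ and the adjacent squares of the same
size. Given $a_1,a_2,a_3\in\supp\nu$, let $Q$ be the smallest square of the
tree with $a_1\in Q$ and $|Q|>\diam\{a_1,a_2,a_3\}$. Then $a_2,a_3\in\hat Q$ and
$1+\diam\{a_1,a_2,a_3\}\ge|Q|/M$. Therefore
\[
 \En(\nu)\le M^{1/4}\sum\nolimits_Q|Q|^{-1/4}\nu(\hat Q)^3
 \le9^3M^{1/4}\sum\nolimits_QI(Q)\le K\|\nu\| .
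\]
Together with (\ref{leaf}), this shows that $c\nu$ is admissible in (\ref{cap})
for a universal $c>0$. Thus $\kap h\ge c\|\nu\|=c\,d^{1/4}m_h(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By monotone convergence and Lemma \ref{elem}(a), we may assume that $h$ is
finite. Let $h_n:=h1_{T_n(x)}$ and $k_n:=k_n(h,x)$.

If $n\ge6$, let $j$ be maximal with $M^j\le2^{n-6}$. Then $T_n(x)$ is covered
by at most $K$ disjoint squares of side $M^j$, each of which meets $T_n(x)$.
Their distance from $x$ is at least $2^{n-2}\ge16M^j$. By (\ref{sub}) and
Proposition \ref{tree},
\[
 m_{h_n}(x)\le K2^{-n/4}\kap h_n=K2^{-n/8}k_n .
\]
The same holds for $n<6$, since
$m_{h1_{\{a\}}}(x)\le1\wedge h(a)=\kap(h1_{\{a\}})$. Summing over $n$ and using
(\ref{sub}) again, we obtain the upper bound in (\ref{series}).

For the lower bound, let $J_0$ be the set of even or the set of odd indices,
whichever contributes more to the series. Let $J$ be the shortest initial
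segment of $J_0$ with $\sum_Jk_n^2\ge1$, or $J:=J_0$ if there is none. Then
$\sum_Jk_n^2\le5$. In the first case let $n_1:=\max J$. Since $\sum_Jk_n\ge1$,
we have $\sum_J2^{-n/8}k_n\ge2^{-n_1/8}$, whereas the terms with $n>n_1$ add up
to at most $K2^{-n_1/8}$. So, in both cases,
\[
 \Lambda:=\sum\nolimits_{n\in J}2^{-n/8}k_n
 \ge c\sum\nolimits_{n\ge0}2^{-n/8}k_n .
\]

Let $\nu_n$ attain the maximum in (\ref{cap}) for $h_n$, and let
$\nu:=\sum_J\nu_n$. The first sum in Lemma \ref{taylor} is at least $c\Lambda$.
We show that the second is at least $-K\Lambda$, using (I2) and the symmetry of
$U_4$.

If $a_1,a_2,a_3$ lie in the same shell $T_n(x)$, we label them so that
$|a_2-a_3|$ is their diameter. These triples contribute at least
$-K\sum_J2^{-n/4}\En(\nu_n)\ge-K\Lambda$.

Otherwise their shells have indices $i\le j\le n$ in $J$ with $i\le n-2$. We
label the points so that $a_1\in T_j(x)$, $a_2\in T_i(x)$, $a_3\in T_n(x)$.
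Then $U_4\ge-K2^{-(j+n)/4}$, and these triples contribute at least
\[
 -K\sum_{n\in J}2^{-n/8}k_n\sum_{i,j\in J,\ i\le j}2^{(i-j)/8}k_ik_j
 \ge-K\Lambda\sum_{j\in J}k_j^2\ge-K\Lambda .
\]

Hence $m_h(x)\ge m_{t\nu}(x)\ge(ct-Kt^3)\Lambda$ for $0\le t\le1$. A small
universal $t$ gives the lower bound.

In the situation of (\ref{far}), the support of $h$ meets at most three shells
$T_n(z)$, and these satisfy $2^n\approx|z-x|$. So (\ref{far}) follows from
(\ref{series}) and Lemma \ref{elem}(b).
\end{proof}

Comparing (\ref{far}) with Proposition \ref{local}(b), we see that the number
$\kappa$ of that proposition satisfies
\begin{equation}\label{kappa}
 \kappa\approx R^{-1/8}\kap h .
\end{equation}

\section{Proof of the screening criterion}

We fix a field $h$ and a point $x$, and write again $h_n:=h1_{T_n(x)}$ and
$k_n:=k_n(h,x)$.

\begin{proposition}\label{conv}
We have $e_h(x)\ge1-K\sum_nk_n^2$.
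\end{proposition}

\begin{proof}
Let $N\ge1$ and $|z-x|\ge2N$. It suffices to prove that
\begin{equation}\label{conv1}
 \tau(x,z)-\tau_h(x,z)\le K\tau(x,z)\sum\nolimits_nk_n^2
\end{equation}
for every finite field $h$ supported by $B(x,N)$. Let
$g_n:=h_0+\dots+h_n$, $g_{-1}:=0$, and $g_{n,t}:=g_{n-1}+th_n$. By (I1) and
(\ref{sub}),
\begin{align*}
 \tau_{g_{n-1}}(x,z)-\tau_{g_n}(x,z)
 &\le2m_{g_n}(z)\int_0^1\sum\nolimits_yh_n(y)\,\tau_{g_{n,t}}(x,y)\,dt\\
 &=2m_{g_n}(z)\bigl(m_{g_n}(x)-m_{g_{n-1}}(x)\bigr)
 \le2m_{g_n}(z)\,m_{h_n}(x).
\end{align*}
By Theorem \ref{main} and (\ref{sub}),
\[
 m_{h_n}(x)\le K2^{-n/8}k_n,\qquad
 m_{g_n}(z)\le K\tau(x,z)\sum\nolimits_{i\le n}2^{i/8}k_i .
\]
Since $\sum_{i\le n}2^{(i-n)/8}k_ik_n\le K\sum_nk_n^2$, where the first sum
runs over all pairs $i\le n$, we obtain (\ref{conv1}).
\end{proof}

For the other direction we pass to a lacunary sequence of shells, as in the
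classical proofs of Wiener's test (see \cite{Lam}).

\begin{proposition}\label{div}
If $e_h(x)>0$, then $\sum_nk_n^2<\infty$.
\end{proposition}

\begin{proof}
Let $\eta:=e_h(x)/2$. With $c_0,K_0$ from Proposition \ref{loss}, we choose
$L_1\ge64$ such that $K_0L_1^{-1/12}\le c_0\eta/2$, and then an integer $j$
with $2^j\ge4L_1$.

For $n\ge j$ let $r_n:=\lfloor2^{n-1}/L_1\rfloor$, so that
$r_n\ge2^{n-2}/L_1\ge2^{n-j}$. The shell $T_n(x)$ is covered by $p$ balls with
radius $r_n$ and centers in $T_n(x)$, where $p$ depends only on $L_1$. By Lemma
\ref{elem}, there are $y_n\in T_n(x)$ and a finite field $f_n\le h_n$,
supported by $B(y_n,r_n)$, such that $\kap f_n\ge p^{-3/2}\kap h_n$.

Let $j\le n_1<\dots<n_q$ be congruent modulo $j$, and let
$g_i:=f_{n_1}+\dots+f_{n_i}$, $g_0:=0$. Since $g_i\le g_q\le h$, there is a
point $z$ with $|z-x|\ge2^{n_q+4}$ such that
\[
 \tau_{g_i}(x,z)\ge\eta\,\tau(x,z)\qquad\mbox{for }0\le i\le q .
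\]
The field $g_{i-1}$ is supported by $B(x,r_{n_i})$, and
$|y_{n_i}-x|\ge L_1r_{n_i}$. So Proposition \ref{loss} applies to $g_{i-1}$ and
$f_{n_i}$, with $\ve\le L_1^{-1/12}$. By (\ref{kappa}),
$\kappa'\ge c\,p^{-3/2}k_{n_i}$. Hence
\[
 \tau_{g_{i-1}}(x,z)-\tau_{g_i}(x,z)\ge c\,\eta\,p^{-3}k_{n_i}^2\,\tau(x,z).
\]
Summing over $i$ gives $\sum_ik_{n_i}^2\le Kp^3/\eta$. This bound does not
depend on $q$, and there are only $j$ residue classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wiener}]
The first two assertions are Propositions \ref{conv} and \ref{div}. For the
last one, we apply them to the fields $h1_{B(x,r)^c}$.
\end{proof}

\section{Application to removable sets}

Let $E\ne\emptyset$ be compact. Let $\mathcal I(\nu)$ denote the triple
integral in Corollary \ref{removable}, and let
$\Kap E:=(\inf\mathcal I(\nu))^{-1/2}$, the infimum being taken over the
probability measures on $E$.

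\begin{lemma}\label{limit}
$\lim_{n\to\infty}n^{-1/8}\kap E_n=\Kap E$.
\end{lemma}

\begin{proof}
Let $\nu$ be a probability measure on $E$. Its image under a Borel map sending
$a$ to a lattice point nearest to $na$ has energy at most
$n^{-1/4}\mathcal I(\nu)$. So $\kap E_n\ge n^{1/8}\Kap E$.

Conversely, let $\nu_n$ be a probability measure of least energy on $E_n$, and
let $\tilde\nu_n$ be its image under $a\mapsto a/n$. If $n\ge1/\delta$, then
\[
 n^{1/4}\En(\nu_n)\ge\iiint(\delta+\diam\{a_1,a_2,a_3\})^{-1/4}\,
 d\tilde\nu_n^{\otimes3}.
\]
Every weak limit point of $(\tilde\nu_n)$ is a probability measure on $E$.
Letting $n\to\infty$ along subsequences and then $\delta\to0$, we get
$\liminf n^{1/4}\En(\nu_n)\ge(\Kap E)^{-2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{removable}]
By Fubini's theorem,
\[
 \mathcal I(\nu)\approx\int\!\!\int_0^\infty
 \Bigl(\frac{\nu(\{|\cdot-a|\le s\})}{s^{1/8}}\Bigr)^2\,\frac{ds}s\,d\nu(a).
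\]
This is the Wolff energy in the plane for the order $5/4$ and the exponent
$3/2$. So (2) and (3) are equivalent, by Wolff's inequality and the dual
definition of Bessel capacities (see \cite[Chapter 2 and Section 4.5]{AH}).

Let $D$ be compact and disjoint from $E$. In the rest of the proof, constants
may depend on $D$ and $E$, and $n$ is large. For a finite field $h$, let
$\varphi_h:=\la w_h\mid\sigma|_{D_n}\ra$. This is the density of the law of
$\sigma|_{D_n}$ under $\mu_h$ with respect to its law under $\mu$. It is
increasing, so it is largest when all spins in $D_n$ are $+1$, and
\[
 \log\max\varphi_h=\int_0^\infty\sum\nolimits_{y\in D_n}
 \bigl(m_{h+t1_{D_n}}(y)-m_{t1_{D_n}}(y)\bigr)\,dt .
\]
By (\ref{sub}), the right side is subadditive in $h$. We cover $E_n$ by a
bounded number of balls $B(x,r)$ with $r\approx n$ and
$B(x,4r)\cap D_n=\emptyset$. If $h$ is supported by one of them, then
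Proposition \ref{local} and (\ref{kappa}) give
\[
 \max\varphi_h\le\max\E_{x,4r}w_h\le1+Kn^{-1/8}\kap h .
\]
Adding over the balls and letting the field on $E_n$ tend to infinity, we see
that the density $\varphi$ belonging to $\mu_{E_n}$ satisfies
\begin{equation}\label{dens}
 \varphi\le\exp(Kn^{-1/8}\kap E_n).
\end{equation}
Since $\la\varphi\ra=1$, Lemma \ref{limit} shows that (2) implies (1).

Suppose now that $\Kap E>0$. Let $D$ be a closed square disjoint from $E$, and
let $Y:=n^{-15/8}\sum_{y\in D_n}\sigma_y$. By (F2), $\la Y^2\ra\le K$. By
Theorem \ref{main} and Lemmas \ref{elem}(b) and \ref{limit},
$m_{E_n}\ge cn^{-1/8}$ on $D_n$. By (\ref{dens}), $\varphi\le K$. Hence
\[
 c\le\la(\varphi-1)Y\ra\le K\la(\varphi-1)^2\ra^{1/2}
 \le K\la|\varphi-1|\ra^{1/2},
\]
and $E$ is not removable.
\end{proof}

\section{Application to regular sets}

By (\ref{far}) and (\ref{sub}),
\[
 \kap\bigl(h1_{\{|\cdot-x|<2^n\}}\bigr)
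 \le K\sum\nolimits_{i\le n}\kap(h1_{T_i(x)}).
\]
So the series in (\ref{series}) and (\ref{W}) change only by bounded factors if
the shells are replaced by the balls $\{|\cdot-x|<2^n\}$.

\begin{proof}[Proof of Corollary \ref{regular}]
Constants may now depend on $A$. Let
\[
 A_n:=A\cap\{|\cdot-x|<2^n\},\qquad
 s_n:=\sum\nolimits_{i=0}^n2^{i(2\alpha-1/4)} .
\]
We claim that, for $0<t\le\infty$,
\begin{equation}\label{capreg}
 \kap(t1_{A_n})\approx2^{n\alpha}\min\{t,s_n^{-1/2}\}.
\end{equation}
For every measure $\nu$ on $A_n$,
\[
 \En(\nu)\approx\sum\nolimits_{i=0}^{n+1}2^{-i/4}\,
 \nu^{\otimes3}(\{\diam<2^i\}).
\]
Hence $\En(b1_{A_n})\le Kb^32^{n\alpha}s_n$ for $b>0$, which gives the lower
bound in (\ref{capreg}). On the other hand, $A_n$ can be partitioned into at
most $K2^{(n-i)\alpha}$ sets of diameter less than $2^i$. By H\"older's
inequality, $\En(\nu)\ge c\|\nu\|^32^{-2n\alpha}s_n$. Together with
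$\|\nu\|\le t\,\#A_n$ for $\nu\le t1_{A_n}$, this gives the upper bound.

Let $t\le1$. If $\alpha>1/8$, then Theorem \ref{main} and (\ref{capreg}) yield
\[
 m_{t1_A}(x)\approx\sum\nolimits_n\min\{t\,2^{n(\alpha-1/4)},2^{-n/8}\}.
\]
The two terms agree where $2^{-n/8}=t^{1/(8\alpha-1)}$, and summing on both
sides of this point gives the stated orders. If $\alpha\le1/8$, the $n$-th term
of the series is at most $Kt2^{n(\alpha-1/4)}$ and the first is at least $ct$.
So the sum has order $t$.

Finally, for $0<t\le\infty$, the series (\ref{W}) is comparable to
\[
 \sum\nolimits_n2^{n(2\alpha-1/4)}\min\{t^2,1/s_n\}.
\]
Its terms decay geometrically if $\alpha<1/8$, have order $1/n$ for large $n$
if $\alpha=1/8$, and stay away from zero if $\alpha>1/8$. Theorem \ref{wiener}
completes the proof.
\end{proof}

\section{Appendix}

Estimates like Lemma \ref{mix}(a) are known (see, for example,
\cite[Appendix A]{HPX}). We include the short argument, since we need it in
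both directions.

\begin{proof}[Proof of Lemma \ref{mix}]
All balls are centered at $x$, and we write $B_s$ for $B(x,s)$.

(a) Let $p(\eta,\xi)$ be the joint law of the spins on $\partial B_r$ and
$\partial B_{2r}$. It inherits the FKG lattice condition from $\mu$. Hence
\[
 q(\eta,\xi):=\frac{p(\eta,\xi)\,p(-,-)}{p(\eta,-)\,p(-,\xi)}
\]
is increasing in both variables, and $1\le q\le q(+,+)$. The number
$q(+,+)^{-1/2}=p(+,-)/p(+,+)$ is the probability that no open path crosses the
annulus, under the FK measure in which all its boundary vertices are wired
together. By (F1), $q\le K$. So $p$ is comparable to a product, and hence to
the product of its marginals. By the Markov property, this proves (a). It also
shows that
\begin{equation}\label{out}
 \bigl|\la F\mid\sigma|_{B_r}\ra\bigr|\le K\la|F|\ra
\end{equation}
if $F$ depends on finitely many spins at distance at least $2r$ from $x$.

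(b) By (a), we may assume that $R/r$ is large. Let $\xi$ be a configuration on
$\partial B_R$, and let $F$ be the indicator function of the event
$\sigma|_{\partial B_R}\in\{\xi,-\xi\}$. Let $R':=\lfloor R/2\rfloor$ and
\[
 f_1:=\E_{x,2r}f,\qquad F_1:=\la F\mid\sigma|_{B_{R'}}\ra .
\]
These are even functions of the spins on $\partial B_{2r}$ and
$\partial B_{R'}$, respectively. By (a) and (\ref{out}),
$|f_1|\le K\la|f|\ra$ and $|F_1|\le K\la F\ra$. Since $f$ is even,
\[
 \bigl(\E_{x,R}f(\xi)-\la f\ra\bigr)\la F\ra
 =\Cov_\mu(f,F)=\Cov_\mu(f_1,F_1).
\]
So it suffices to prove that
\begin{equation}\label{cov}
 |\Cov_\mu(f_1,F_1)|\le K(r/R)^{1/3}\|f_1\|_\infty\|F_1\|_\infty .
\end{equation}

We choose integers $s,t$ such that the ratios $s/(2r)$, $t/s$ and $R'/(t+1)$
are at least $2$ and comparable to $(R/r)^{1/3}$. Let $G$ be the event that
each of the annuli
\[
 \{2r\le|\cdot-x|\le s\},\qquad\{t+1\le|\cdot-x|\le R'\}
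\]
has at most one crossing cluster. By (F3), $\phi(G^c)\le K(r/R)^{1/3}$.

Let $\bar f$ and $\bar F$ be the conditional means of $f_1$ and $F_1$ given
$\omega$. On $G$, at most one cluster meets both $\partial B_{2r}$ and
$\partial B_{R'}$. Given $\omega$ and the sign of this cluster, $f_1$ and $F_1$
are independent. Their means do not depend on that sign, because both functions
are even. So the conditional mean of $f_1F_1$ given $\omega$ equals
$\bar f\bar F$ on $G$.

Now $\bar f$ is a function of the partition of $\partial B_{2r}$ into clusters.
Let $\tilde f$ be the same function of the partition induced by the edges in
$B_s$. Similarly, let $\tilde F$ be obtained from $\bar F$ by using only the
edges in $\Z^2\setminus B_t$. If the two partitions of $\partial B_{2r}$
differ, then two distinct clusters of $\omega|_{B_s}$ cross the first annulus.
The same argument applies to $\partial B_{R'}$ and the second annulus. Hence
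$\tilde f=\bar f$ and $\tilde F=\bar F$ on $G$, and
\[
 |\Cov_\mu(f_1,F_1)|\le|\Cov_\phi(\tilde f,\tilde F)|
 +K\phi(G^c)\|f_1\|_\infty\|F_1\|_\infty .
\]
By (F3), $|\Cov_\phi(\tilde f,\tilde F)|\le K(s/t)\|f_1\|_\infty\|F_1\|_\infty$.
This proves (\ref{cov}).
\end{proof}

\end{document}
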